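\documentclass[11pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2cm]{geometry}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cX}{\mathcal X}
\newcommand{\PP}{\mathbb P}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\dm}{\,\mathrm d\mathfrak m}
\newcommand{\rr}{\mathsf r}
\newcommand{\ee}{\mathsf e}
\newcommand{\ii}{\mathbf i}
\renewcommand{\Re}{\operatorname{Re}}
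\DeclareMathOperator{\dv}{div}

\title{Existence and Uniqueness for Interacting Power-Law Vortices\\ in the 2D Euler Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the 2D Euler equations with an initial vorticity made of finitely many radial cores, singular like $|x-z_i|^{-\alpha_i}$ with $0<\alpha_i<1$, and of a bounded background which is constant near each core. The configuration need not be symmetric or small. We prove that, for a short time, there is exactly one weak solution with vorticity in $L^1\cap L^2$, and that it transports the singularities. We also show that a strained vortex instantly develops a second singularity, of order $|x-z_i(t)|^{\sqrt{4-\alpha_i(2-\alpha_i)}-2}$.
\end{abstract}

\section*{Introduction}

This article deals with the motion of algebraic point singularities of the vorticity in an ideal planar fluid. The vorticity $\omega$ and the velocity $u$ obey
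\begin{equation}\tag{Euler}\label{Euler}
\partial_t\omega+u\cdot\nabla\omega=0,\qquad u=\nabla^\perp\Delta^{-1}\omega=K\star\omega,\qquad K(x)=\frac{x^\perp}{2\pi|x|^2}.
\end{equation}
Yudovich proved uniqueness for bounded integrable vorticity \cite{Y63}, and later for slightly unbounded vorticity, such as a $\log\log$ singularity \cite{Y95}. In $L^1\cap L^p$ with $2\le p<\infty$, weak solutions exist \cite{DM} but uniqueness fails. This was shown by Vishik with a force \cite{Vishik}, and without force in the recent preprints \cite{Choi,Coic,HQSZ1}. Uniqueness does hold for Baire-generic data \cite{Galeati}, but this does not tell whether a given unbounded vorticity determines its evolution.

The simplest algebraic singularity is the power-law vortex $|x|^{-\alpha}$. On its own it is stationary. Binz and Coiculescu \cite{BC} prove that it stays so among renormalized solutions, as does any radial monotone vortex of one sign, and they solve the linearized equation explicitly. Uniqueness is also known for a class of stationary arrays of neutral vortices \cite{HQSZ2}.

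Much less is known when the singular vortices move one another. Drivas, Elgindi and La \cite{DEL} showed that $\log\log$ vortices travel with the fluid, up to bounded remainders. They point out that algebraic singularities are not preserved by a general smooth flow, and for such vortices they obtain only a conditional uniqueness statement. Elgindi, Murray and Said \cite{EMS} found a local well-posedness class with algebraic singularities along rays, for data that are odd and $m$-fold symmetric with $m\ge3$. Self-similar spirals emanating from homogeneous data are constructed in \cite{Elling,SWZ}. To our knowledge, uniqueness and propagation were open already for two power-law vortices.

We settle both questions, locally in time, for any finite number of power-law vortices with radial initial cores and exponents in $(0,1)$. The vortices may be placed in a bounded background, which we take constant near the cores. This is the analogue of the plateau assumption used for point-vortices in \cite{MP,LM}. Uniqueness holds among all weak solutions with vorticity in $L^1\cap L^2$.

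The main obstacle is the strain that each vortex feels from the rest of the flow. A steady linear perturbation of the stream function of $|x|^{-\alpha}$ solves $\Delta\psi+\alpha(2-\alpha)r^{-2}\psi=0$. The quadrupole solution is $r^{\mu}\cos2\Theta$ with $\mu=\sqrt{4-\alpha(2-\alpha)}<2$, so the strain is amplified without bound towards the centre. The remainder is therefore unbounded, and Yudovich's argument does not apply to it.

The proof has two parts. We first construct a solution whose level curves remain graphs around the moving centre. Here we use the Gamma-function multiplier of \cite{BC}, a smoothing estimate in the spirit of Kato \cite{Kato}, and analytic norms with decreasing radius as in \cite{Chemin}. We then compare any weak solution with this one by means of a relative energy. This functional is a time-dependent form of those of Arnold \cite{Arnold} and Wan and Pulvirenti \cite{WP}. As in Brenier's work on the hydrostatic equations \cite{Brenier}, its Casimir part varies along the level curves. Its coercivity rests on a strict form of the Riesz rearrangement inequality, which we prove.

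\section{Presentation of the Problem and Main Result}

\subsection{Power-Law Vortices in a Bounded Background}

A \emph{weak solution} on $[0,T]$ is a function $\omega\in L^\infty(0,T;L^1\cap L^2(\R^2))$ which satisfies \eqref{Euler} and the initial condition in the sense of distributions. One exists for every datum in $L^1\cap L^2$ \cite{DM}. Its velocity is divergence-free and bounded in $L^1+L^\infty$, with gradient bounded in $L^2$. For such a field, the transport equation has exactly one solution in $L^\infty(0,T;L^2)$ for each datum in $L^2$. This solution is renormalized and is carried by a measure-preserving flow \cite{DL}.

\begin{definition}[Power-law core]
A \emph{core} of exponent $\alpha\in(0,1)$ and intensity $c\neq0$ is a function $\bar\omega\in C^\infty((0,\infty))$ with bounded support such that $\bar\omega(r)=c\,r^{-\alpha}$ for small $r$. Its \emph{radius} is the supremum of its support.
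\end{definition}

We consider the initial data
\begin{equation}\label{data}
\omega_0(x)=\sum_{i=1}^N\bar\omega_i(|x-z_i|)+g_0(x),\qquad g_0\in L^1\cap L^\infty(\R^2),
\end{equation}
where $\bar\omega_i$ is a core of exponent $\alpha_i$ and intensity $c_i$. We assume that there are disjoint discs $B(z_i,R_i)$, with $R_i$ larger than the radius of $\bar\omega_i$, on each of which $g_0$ equals a constant $\beta_i$.

\begin{theorem}\label{main}
Let $\omega_0$ be as in \eqref{data} and put $\mu^{(i)}=\sqrt{4-\alpha_i(2-\alpha_i)}$. There is a time $T>0$ for which the following statements hold.
\begin{itemize}
\item[$(i)$] Existence and uniqueness: \eqref{Euler} has exactly one weak solution on $[0,T]$ with datum $\omega_0$.
\item[$(ii)$] Propagation of the singularities: there are Lipschitz curves $z_i(t)$ starting at $z_i$, and bounded complex functions $\lambda_i(t)$, such that $\omega$ is bounded away from these curves and, uniformly on $[0,T]$,
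\begin{equation}\label{expansion}
\omega\big(t,z_i(t)+re^{i\Theta}\big)=c_i\,r^{-\alpha_i}+r^{\mu^{(i)}-2}\Re\big(\lambda_i(t)e^{2i\Theta}\big)+O(1)\qquad\text{as }r\to0.
\end{equation}
\item[$(iii)$] Secondary singularity: suppose that the initial velocity generated by $g_0$ and the other cores has nonzero strain (symmetric gradient) at $z_i$. Then $t^{-(2-\mu^{(i)})/\alpha_i}\lambda_i(t)$ has a finite nonzero limit as $t\to0^+$.
\end{itemize}
\end{theorem}

The three points are proved in Section~\ref{sec:several}, from the results on a single core obtained in Sections~\ref{sec:existence} to~\ref{sec:secondary}. We add some comments.

The cores may have different signs, exponents and sizes, and their profiles need not be monotone. Point $(iii)$ applies, for instance, to any two positive cores with $g_0=0$. It shows that the structure ``singular vortex plus bounded remainder'' of \cite{DEL} is not preserved for power laws, and \eqref{expansion} says what replaces it. Some bound on the vorticity of the competing solutions is needed in $(i)$: without one, truncated power-law vortices have infinitely many admissible evolutions \cite{Mengual}. We do not treat long times, exponents $\alpha_i\ge1$, non-radial initial cores, or backgrounds that vary on the cores.

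\subsection{One Core in an External Field}

Multiplying the vorticity by a positive constant rescales time, and a reflection changes its sign. We may thus study a core $\bar\omega$ of intensity $2-\alpha$, initially centred at the origin. Let $r_0$ be its radius and let $R>r_0$. An \emph{external field} is a divergence-free field $u^e$ on $[0,T]\times B_R$, with constant curl $\beta$ and with norm at most $\Lambda$ in $W^{1,\infty}(0,T;L^2(B_R))$. The core evolves by
\begin{equation}\label{core}
\partial_t\omega+(K\star\omega+u^e)\cdot\nabla\omega=0,\qquad\omega(0,x)=\bar\omega(|x|).
\end{equation}
Implicit constants depend on $\bar\omega,R,\beta,\Lambda$, but never on $T\le1$. We set
\[
\kappa=\alpha(2-\alpha),\qquad\mu_k=\sqrt{k^2-\kappa},\qquad\nu=\mu_2-2+\alpha .
\]
Since $2-\alpha/2<\mu_2<2$, we can fix $\gamma$ such that
\begin{equation}\label{gamma}
\alpha/2<\gamma<\nu<\alpha .
\end{equation}

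\begin{theorem}[Regular core]\label{th:exist}
For every small enough $T$, equation \eqref{core} has a solution on $[0,T]$ of the form $\omega(t,z(t)+\cX_t(x))=\bar\omega(|x|)$. Here $|\dot z|\lesssim1$, $\cX_t(0)=0$ and $|D\cX_t-\mathrm{Id}|\lesssim T^{1/2}$. For $\rho\le r_0$ the set $D_\rho(t)=\cX_t(B_\rho)$ has area $\pi\rho^2$, and $z(t)+D_\rho(t)$ moves with the fluid. In polar coordinates $D_\rho=\{r<\rr_\rho(t,\Theta)\}$, with
\begin{equation}\label{graphs}
|\partial_\rho\rr_\rho-1|\lesssim T^{1/2},\qquad|\partial_t\rr_\rho|\lesssim\rho .
\end{equation}
The stream function $\Psi^\sharp$ in the frame of $z(t)$ vanishes at the origin with its gradient, and for small $r$,
\begin{equation}\label{stream}
\partial_r\Psi^\sharp=r^{1-\alpha}\big(1+O(r^\gamma)\big),\qquad|\nabla^2\Psi^\sharp|\lesssim r^{-\alpha},\qquad|\nabla\partial_t\Psi^\sharp|\lesssim r^{1-\alpha}.
\end{equation}
\end{theorem}

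\begin{theorem}[Weak-strong stability]\label{th:stab}
Let $\omega_1$ be the regular core in an external field $u_1^e$. Let $u_2$ be a divergence-free field on $[0,T]\times\R^2$ with $|u_2|\le\Lambda$ and $\nabla u_2\in L^\infty(0,T;L^2)$, and let $\omega_2$ be $\bar\omega(|x|)$ transported by $u_2$. Assume that $u_2=K\star\omega_2+u_2^e$ in $B_R$ for an external field $u_2^e$. If $T$ is small enough, there is an absolutely continuous function $\cE$, with $\cE(0)=0$, such that
\[
\|K\star(\omega_2-\omega_1)\|_{L^2}^2\lesssim\cE,\qquad\dot\cE\lesssim\cE+\|u_2^e-u_1^e\|_{L^2(B_R)}^2 .
\]
\end{theorem}

\section{Functional Analysis and the Linearized Operator}

\subsection{Wiener Algebras on Shells}

In this section functions live on the cylinder $(y,\theta)\in\R\times\R/2\pi\mathbb Z$, where $y$ stands for $\log r$, and $\nabla=(\partial_y,\partial_\theta)$. We write $f=\sum_kf_k(y)e^{ik\theta}$. The projection $\PP$ removes the mode $k=0$, and $\Pi$ keeps only the modes $k=\pm2$. The angular velocity of the vortex $(2-\alpha)r^{-\alpha}$ is
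\[
\Omega(y)=e^{-\alpha y}.
\]
For $j\in\mathbb Z$ let $I_j=[j-1,j+1]$, and let $\phi_j=\phi_0(\cdot-j)$ be a smooth partition of unity with $\phi_j$ supported in $I_j$. For a function of $y$, let $|f|_j$ be the infimum of the total variations of the measures $\mathfrak n$ such that
\[
f(y)=\int e^{i\eta\Omega(y)}\dd\mathfrak n(\eta)\qquad\text{on }I_j .
\]
This is an algebra norm, unchanged under multiplication by $e^{i\eta\Omega}$. A translation in $y$ multiplies $\Omega$ by a constant, so $\|f\|_{L^\infty(I_j)}\le|f|_j\lesssim\|f\|_{C^1(I_j)}$ uniformly in $j$.

\begin{definition}
Let $\tau_0>0$ and $\tau(t)=\tau_0(1-t/T)$. For $f(t,y,\theta)$, $s\in\R$ and $p\in\{1,\infty\}$, set $\|f(t)\|_j=\sum_ke^{\tau(t)|k|}|f_k(t)|_j$ and
\[
\|f\|_{\cA^s_p}=\sup_je^{-s\min(j,0)}\big\|\,\|f(t)\|_j\big\|_{L^p(0,T)},\qquad
\|f\|_{\cB^s_p}=\|f\|_{\cA^s_p}+\|f_\theta\|_{\cA^s_p}+\|f_y\|_{\cA^{s-\alpha}_p}.
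\]
\end{definition}

Thus functions in $\cA^s_\infty$ are $O(r^s)$ near the vortex. The following rules hold for $\cA$ and for $\cB$:
\begin{equation}\label{rules}
\|ff'\|_{\cA_p^{s+s'}}\lesssim\|f\|_{\cA_\infty^s}\|f'\|_{\cA_p^{s'}},\qquad\|f\|_{\cA^s_1}\le T\|f\|_{\cA^s_\infty},\qquad\Big\|\int_0^tf\Big\|_{\cA^s_\infty}\le\|f\|_{\cA^s_1}.
\end{equation}
Moreover $\Omega\in\cB^{-\alpha}_\infty$. A statement such as $f\in\cA^s_p$ will always mean that the norm is $\lesssim1$. We say that $f$ has \emph{size} $\delta$ in a space if its norm there is $\lesssim\delta$.

\subsection{Multipliers and Transport}

A \emph{multiplier} $m=(m_k(s))$ maps $e^{sy+ik\theta}$ to $m_k(s)e^{sy+ik\theta}$. It has \emph{order $-n$ on an open interval $\mathcal I$} if each $m_k$ is holomorphic for $\Re s\in\mathcal I$ and $|\partial_s^pm_k(s)|\le C_p\langle s\rangle^{-n-p}$ for all $p$, uniformly in $k$ and locally uniformly in $\Re s$.

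\begin{lemma}\label{lem:mult}
Let $m$ have order $-n$ on $\mathcal I$, with $n\in\{0,1\}$, and let $s\in\mathcal I$. Then
\[
\big|m_k(\partial_y)(\phi_le^{i\eta\Omega})\big|_j\lesssim e^{s(j-l)}\langle\eta\Omega(l)\rangle^{-n}.
\]
Consequently, for $s_1,s_2\in\mathcal I$,
\begin{equation}\label{matrix}
\|mf\|_j\lesssim\sum_l\min\big(e^{s_1(j-l)},e^{s_2(j-l)}\big)\|f\|_l ,
\end{equation}
and $m$ is bounded on $\cA^s_p$ whenever $0$ and $s$ belong to $\mathcal I$.
\end{lemma}

\begin{proof}
By translation we take $l=0$. For $|j|\le3$, the localized operator is pseudo-differential of order $-n$, and it remains so in the variable $\Omega$ \cite[Theorem 18.1.17]{Hor}. Hence $e^{-i\eta\Omega}m_k(\partial_y)(\phi_0e^{i\eta\Omega})$ is a symbol, bounded in $C^1(I_j)$ by $C\langle\eta\rangle^{-n}$. For $|j|>3$, integrate on the line of real part $s$: away from $0$, the convolution kernel is smooth and its derivatives are $O(e^{sy})$. One integration by parts against $e^{i\eta\Omega}$ gives the bound in $C^1(I_j)$. Finally, \eqref{matrix} follows by writing $\phi_lf_k$ as a superposition of the waves $\phi_le^{i\eta\Omega}$.
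\end{proof}

\begin{lemma}\label{lem:transport}
Let $f=\PP f$ solve $(\partial_t+\Omega\partial_\theta)f=f'$, and put $[f]_j=\|f(0)\|_j+\int_0^T\|f'\|_j\dd t$.
\begin{itemize}
\item[(a)] We have $\sup_t\|f\|_j\le[f]_j$ and $\int_0^T\|f_\theta\|_j\dd t\le T[f]_j/\tau_0$.
\item[(b)] If $m$ has order $-1$ on $\mathcal I$ and $s_1,s_2\in\mathcal I$, then
\[
\int_0^T\|mf\|_j\dd t\lesssim T^{1/2}\sum_l\min\big(e^{s_1(j-l)},e^{s_2(j-l)}\big)\,e^{\alpha\min(l,0)/2}\,[f]_l .
\]
\item[(c)] For any function $f^*$,
\[
\int_0^T\Big|\iint\phi_l\,f^*f\,e^{\pm2i\theta}\dd y\dd\theta\Big|\dd t\lesssim e^{\alpha l}\Big(\|f^*(0)\|_l+\int_0^T\|f^*_t\|_l\dd t\Big)[f]_l .
\]
\end{itemize}
\end{lemma}

\begin{proof}
By Duhamel's formula and Minkowski's inequality, it is enough to consider a single wave $f=e^{i(\eta-kt)\Omega+ik\theta}$ with $k\ne0$, switched on at a time $t'$. Point (a) follows from $\int_{t'}^T|k|e^{(\tau(t)-\tau(t'))|k|}\dd t\le T/\tau_0$. Point (b) follows from Lemma~\ref{lem:mult} and
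\[
\int_0^T\langle(\eta-kt)\Omega(l)\rangle^{-1}\dd t\lesssim\min\big(T,(T/\Omega(l))^{1/2}\big).
\]
For (c), write $f^*=f^*(0)+\int_0^tf^*_t$. This reduces $f^*$ to a static wave $e^{i\eta'\Omega+ik'\theta}$, switched on at some time. The inner integral is then $\lesssim\langle(\eta+\eta'-kt)\Omega(l)\rangle^{-2}$, whose time integral is $\lesssim\Omega(l)^{-1}$.
\end{proof}

\subsection{The Linearized Operator}

A small displacement $h$ of the level curves of the power-law vortex, measured in $\log r$, evolves by $h_t+\partial_\theta(\Omega Mh)=0$, where
\[
M_k(s)=1+\frac{\kappa}{\sigma^2-k^2}=\frac{\sigma^2-\mu_k^2}{\sigma^2-k^2},\qquad\sigma=s+2-\alpha,\quad k\ne0 .
\]
The multipliers $M-1$ and $\nabla(M-1)$ have order $-1$ on $(\alpha-1,\alpha)$. Their restrictions to the modes $\pm2$ have order $-1$ on $(-1,\alpha)$. The next multiplier is the one found in \cite{BC}; we need it with bounds in a strip. Set
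\[
b_{\pm1}(s)=\frac{\sigma+1}{\sigma-1+\alpha},\qquad
b_k(s)=\frac{\Gamma\big(1+\frac{\sigma+|k|}\alpha\big)\,\Gamma\big(\frac{\mu_k-\sigma}\alpha\big)}{\Gamma\big(1+\frac{\sigma+\mu_k}\alpha\big)\,\Gamma\big(\frac{|k|-\sigma}\alpha\big)}\quad(|k|\ge2).
\]

\begin{lemma}\label{lem:b}
The multipliers $b$ and $b^{-1}$ have order $0$ on $(-1,\nu)$, and $\Omega Mb=b\,\Omega$ on $\PP\cA^0_p$.
\end{lemma}

\begin{proof}
The relation $\Gamma(x+1)=x\Gamma(x)$ and the identity $\mu_1=1-\alpha$ give $b_k(s-\alpha)=M_k(s)b_k(s)$, which is the stated identity. The bounds are clear for $|k|=1$. For $|k|\ge2$, with $\digamma=\Gamma'/\Gamma$,
\[
\log b_k(s)=\frac1\alpha\int_{\mu_k}^{|k|}\Big[\digamma\Big(1+\frac{\sigma+x}\alpha\Big)-\digamma\Big(\frac{x-\sigma}\alpha\Big)\Big]\dd x .
\]
The interval has length at most $1$. For $\Re s$ in a compact subset of $(-1,\nu)$, both arguments have real part bounded below and modulus comparable to $|k|+|s|$. In that region $\digamma(x)=\log x+O(1)$ and $|\digamma^{(p)}(x)|\lesssim|x|^{-p}$ for $p\ge1$. So $\log b$ has order $0$.
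\end{proof}

In particular $b^{\pm1}$ is bounded on $\cB^s_p$ for $0\le s<\nu$.

\subsection{The Green Operator in Deformed Coordinates}

Write $x=e^{Y+i\Theta}$. Let $\cG$ be the inverse of $\partial_Y^2+\partial_\Theta^2$ given by the multiplier $(s^2-k^2)^{-1}$ on $1<\Re s<2$. If $\omega=O(r^{-\alpha})$ has compact support, then $\cG(e^{2Y}\omega)$ is the Newtonian potential of $\omega$ minus its first-order Taylor polynomial at the origin.

Let $X(y,\theta)=(Y,\Theta)=(y+\xi,\theta+\zeta)$, and denote by $X_\#$ the push-forward of densities. For a list $\ii$ of at most two indices in $\{1,2\}$, define
\[
G^\ii_Xf=e^{-(2-\alpha)y}\,\big(\partial^\ii\cG X_\#(e^{(2-\alpha)y}f)\big)\circ X,\qquad(\partial^1,\partial^2)=(\partial_Y,\partial_\Theta).
\]
We write $G_X$ for the empty list, and $G_0^\ii$ when $X$ is the identity. Note that $\kappa G_0=M-1$ on nonzero modes. Put $\mathbf J=DX$ and $\mathsf A=(\det\mathbf J)\,\mathbf J^{-1}\mathbf J^{-\top}$.

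\begin{lemma}\label{lem:green}
Assume that $\xi,\zeta,\nabla\xi,\nabla\zeta$ are small enough in $\cA^0_\infty$.
\begin{itemize}
\item[(a)] $G^\ii_X$ is bounded on $\cA^s_p$ for $0\le s\le\gamma$, and from $\cA^s_p$ to $\cA^\alpha_p$ for $s>\alpha$.
\item[(b)] At the limiting exponent,
\[
\|G_X^\ii f\|_{\cA^\alpha_1}\lesssim\|f\|_{\cA^\alpha_1}+\sum_{l\le0,\,\pm}\int_0^T\Big|\iint\phi_l\,\Omega f\,e^{-2\xi\pm2i\Theta}\dd y\dd\theta\Big|\dd t .
\]
\item[(c)] For $|\ii|\le1$, the bounds (a) and (b) also hold for $\nabla G^\ii_X$. The derivative of $G_X^\ii f$ along a segment of such maps, with direction $\dot X$, is $\sum_n\big(\dot X_nG_X^{\ii n}f-G_X^{\ii n}(\dot X_nf)\big)$.
\item[(d)] $G_Xf-G_0f=\sum_{n,n'}G_X^{n}\big[(\mathbf J(\mathrm{Id}-\mathsf A))_{nn'}\,G_0^{n'}f\big]$.
\end{itemize}
\end{lemma}

\begin{proof}
For a density $\mathsf d$, the functions $(\cG X_\#\mathsf d)\circ X$ and $(\partial^n\cG X_\#\mathsf d)\circ X$ solve, respectively,
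\begin{equation}\label{elliptic}
\dv(\mathsf A\nabla\varphi)=\mathsf d,\qquad\dv(\mathsf A\nabla\varphi)=\dv(\mathsf d\,\mathbf J^{-1}e_n).
\end{equation}
Take $s\in\{\frac{\alpha-1}2,\nu\}$ and use the norm $\sup_je^{-(s+2-\alpha)j}\|\cdot\|_j$ at a fixed time. By Lemma~\ref{lem:mult}, $\cG$ and its derivatives of order at most two are bounded for this norm. Since $\mathsf A-\mathrm{Id}$ is small, a Neumann series solves \eqref{elliptic} with a bound on $\varphi$ and $\nabla\varphi$. This is the right solution, because no nonzero harmonic function on the cylinder is $O(e^{\sigma Y})$ with $\sigma\notin\mathbb Z$. Applying the bound to each $\phi_lf$, we see that $G_X^\ii$ satisfies \eqref{matrix} with these two exponents. This gives the first half of (a).

The same argument applies with $s=\alpha+\frac12$ to the inverse $\cG^+$ defined on $2<\Re s<3$. The two inverses differ only through the poles at $s=2$:
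\[
(\cG-\cG^+)\mathsf d=-\frac1{8\pi}\sum_\pm e^{2Y\pm2i\Theta}\iint e^{-2Y'\mp2i\Theta'}\,\mathsf d\,\dd Y'\dd\Theta'.
\]
To bound $\|G^\ii_X(\phi_lf)\|_j$ for $j\le0$, use $\cG$ when $l\le j$, and use $\cG^+$ and this formula when $l>j$. The terms coming from the poles are $e^{\alpha j}$ times the moments displayed in (b). These moments are summable over $l>0$, and also over $l\le0$ if $f\in\cA_p^s$ with $s>\alpha$. The shells $j>0$ are covered by the bound on $\cA^0_p$. This proves (b) and the rest of (a).

Point (c) follows from the chain rule and from the fact that the variation of $X_\#\mathsf d$ is $-\dv X_\#(\dot X\mathsf d)$. For (d), the difference between the first solution in \eqref{elliptic} and $\cG\mathsf d$ has source $\dv((\mathrm{Id}-\mathsf A)\nabla\cG\mathsf d)$. We conclude with $X_\#\dv\mathbf d=\dv X_\#(\mathbf J\mathbf d)$.
\end{proof}

\section{Local Existence of Regular Cores}\label{sec:existence}

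This section contains the proof of Theorem~\ref{th:exist}. We view $\bar\omega$ as a function of $y=\log r$ and put $\varrho=-\bar\omega_y/\Omega$, so that $\varrho=\kappa$ for $y$ near $-\infty$. Fix radii $r_0<r_1<r_2<r_3<R$, and $\tau_0>0$ with $r_2e^{2\tau_0}<r_3$. Let $\chi(y)$ be smooth, equal to $1$ for $e^y\le r_1$ and to $0$ for $e^y\ge r_2$. The functions $1-\chi$, $\varrho-\kappa$ and $\bar\omega-(2-\alpha)\Omega$ belong to every $\cB^s_\infty$.

\subsection{Step 1: The Equation for the Material Curves}

We work in the frame of a point $z(t)$, with coordinates $x=e^{Y+i\Theta}$. We look for $X=(y+\xi,\theta+\zeta)$ and set $\omega\circ X=\bar\omega(y)$. The centre must move by
\begin{equation}\label{centre}
\dot z=u^e(t,z)-\frac1{2\pi}\iint e^{Y}(-\sin\Theta,\cos\Theta)\,\bar\omega(y)\det DX\dd y\dd\theta,\qquad z(0)=0 .
\end{equation}
The integral is the self-induced velocity at the centre, and it converges because $\alpha<1$. The stream function in the frame is then $\Psi^\sharp=\Psi+\Psi^e$, where $\Psi=\cG(e^{2Y}\omega)$ and
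\[
\Psi^e(t,x)=\frac\beta4|x|^2+\Re\sum_{n\ge2}\mathsf c_n(t)x^n
\]
is the Taylor series at $z(t)$ of the external stream function, without its affine part. If $\dot z$ is bounded and $T$ is small, interior estimates for harmonic functions give $|\mathsf c_n|+|\dot{\mathsf c}_n|\lesssim r_3^{-n}$.

Fluid particles move by $\dot Y=-e^{-2Y}\Psi^\sharp_\Theta$ and $\dot\Theta=e^{-2Y}\Psi^\sharp_Y$. Put
\[
H=\tfrac12(e^{2\xi}-1),\qquad q=H_t\Theta_\theta-H_\theta\zeta_t=(H\Theta_\theta)_t-(H\zeta_t)_\theta .
\]
The curve with label $y$ is material if and only if $q=-e^{-2y}\partial_\theta(\Psi^\sharp\circ X)$, that is,
\begin{equation}\label{curves}
(H\Theta_\theta)_t+\cF_\theta=0,\qquad\cF=e^{-2y}\Psi^\sharp\circ X-H\zeta_t .
\end{equation}
It suffices to solve \eqref{curves} where $\chi=1$. The function $\zeta$ only parametrizes the curves, and we are free to choose it.

\subsection{Step 2: The Linear Problem}

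Our unknowns are $\dot z$ and a function $S=\PP S$, subject to $\|\dot z\|_{L^\infty}\le\Lambda_1$ and $\|S\|_{\cB^0_1}\le\varepsilon$. The constants $\varepsilon$ (small) and $\Lambda_1$ (large) are fixed in Step~6. Set
\[
\cR_0=\chi\,\PP\,e^{-2y}\Psi^e(0,e^{y+i\theta}),\qquad\cR=\cR_0+\int_0^tS ,
\]
and note that $\cR_0,\nabla\cR_0\in\cA^0_\infty$. A tilde denotes the image under $b^{-1}$. Define $F$, $h$ and $a$ by
\[
(\partial_t+\Omega\partial_\theta)\tilde F=\tilde S,\quad\tilde F(0)=\tilde\cR_0,\qquad h=-\int_0^tF_\theta,\qquad a=(1-M)h .
\]
Then $\Omega\tilde h=\tilde F-\tilde\cR$, and Lemma~\ref{lem:b} gives
\begin{equation}\label{linear}
h_t+F_\theta=0,\qquad F=\Omega Mh+\cR,\qquad h=a+Mh .
\end{equation}
The part $Mh$ is small but oscillates fast. The part $a$ is smoother, and carries the larger response to the strain.

\begin{lemma}\label{lem:linear}
The following bounds hold.
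\begin{itemize}
\item[(1)] $F,\cR\in\cB^0_\infty$. Moreover $h_t$ has size $T$ in $\cB^0_1$, and $h$ has size $T$ in $\cB^0_\infty$.
\item[(2)] $\tilde h,Mh\in\cB^\alpha_\infty$, $\ h\in\cB^\gamma_\infty$, and $a,\nabla a,\nabla a_\theta\in\cA^\gamma_\infty$.
\item[(3)] $h_y$ has size $\|S\|_{\cB^0_1}+T^{1/2}$ in $\cA^0_\infty$.
\item[(4)] $a_t$ and $\nabla a_t$ have size $T^{1/2}$ in $\cA_1^{\alpha/2}$.
\item[(5)] $\Pi a_{tt}$ is the sum of a term in $\cB^0_1$ and a term of size $T^{1/2}$ in $\cB^{-\alpha/2}_1$.
\item[(6)] $(\partial_y+2)a-(2+\nu)\Pi a\in\cB^\alpha_\infty$.
\end{itemize}
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:transport}(a) to $\tilde F$, $\tilde F_\theta$ and $\tilde F_y$. The last one has source $\tilde S_y+\alpha\Omega\tilde F_\theta$. This proves (1), and shows that for $j\le0$
\[
\|\tilde F_y\|_j+\|\tilde\cR_y\|_j\lesssim1+\Omega(j)\big(\|S\|_{\cB^0_1}+T\big).
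\]
For (2), use $\Omega\tilde h=\tilde F-\tilde\cR$ and $\Omega Mh=F-\cR$ on the shells $j\le0$, and (1) on the others. Then apply $b$ and $\nabla(1-M)$. For $j\le0$, the norm $\|\tilde h_y\|_j$ is bounded both by $CT\Omega(j)$ and by $C(\Omega(j)^{-1}+\|S\|_{\cB^0_1}+T)$. For $j>0$ it is $\lesssim T$. This gives (3).

Point (4) is Lemma~\ref{lem:transport}(b), since $a_t=(M-1)b\,\tilde F_\theta$. Likewise $\Pi a_{tt}=(M-1)b\,\Pi(\tilde S_\theta-\Omega\tilde F_{\theta\theta})$. On the modes $\pm2$ the interval $(-1,\nu)$ is available, so the same lemma applied to $\Pi\Omega\tilde F_{\theta\theta}$ gives (5).

Finally $a=-\kappa(\sigma^2-\mu_k^2)^{-1}Mh$ and $s-\nu=\sigma-\mu_2$. The function in (6) is thus the image of $Mh$ under the multiplier
\[
-\frac{\kappa(s+2)}{\sigma^2-\mu_k^2}\quad(|k|\ne2),\qquad-\frac{\kappa}{\sigma+\mu_2}\quad(|k|=2).
\]
The pole at $s=\nu$ has cancelled. This multiplier and its products with $s$ and $k$ have order $0$ on $(-1,\alpha+\frac12)$, since $\mu_3>\frac52$.
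\end{proof}

\subsection{Step 3: Choice of the Angle and the Fixed-Point Map}

We now define $X$ by
\[
\zeta=-(2+\nu)\,\chi\,\partial_\theta^{-1}\Pi a,\qquad H=\frac{\chi h}{1+\zeta_\theta},\qquad\xi=\tfrac12\log(1+2H).
\]
Thus $H\Theta_\theta=\chi h$. As $h$ has zero mean, the curve with label $y$ encloses the area $\pi e^{2y}$. The function $\zeta$ has only two Fourier modes, so its $\theta$-derivatives cost nothing. Lemma~\ref{lem:linear} gives the following.
\begin{itemize}
\item $\xi,\zeta,H\in\cB^\gamma_\infty$ have size $T$ in $\cB^0_\infty$, and $\nabla\zeta\in\cA^\gamma_\infty$.
\item $\nabla\xi$ and $\nabla\zeta$ have size $\|S\|_{\cB^0_1}+T^{1/2}$ in $\cA^0_\infty$. So Lemma~\ref{lem:green} applies if $\varepsilon$ and $T$ are small.
\item $\zeta_t\in\cB^0_\infty$ has size $T^{1/2}$ in $\cB^{\alpha/2}_1$.
\item $\xi_t,H_t,q\in\cA^0_\infty$, and $\xi_t,H_t$ have size $T^{1/2}$ in $\cB^0_1$.
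\end{itemize}
By \eqref{linear}, equation \eqref{curves} holds where $\chi=1$ as soon as $\cR=\chi\PP(\cF-\Omega Mh)$. This identity is true at $t=0$. We therefore look for a fixed point of the map $\mathcal T$ that sends $(S,\dot z)$ to the pair formed by
\[
S^{\rm new}=\chi\,\PP(\cF_t-\Omega Mh_t)
\]
and the right-hand side of \eqref{centre}.

Let us compute $\cF_t$. Differentiating $\omega\circ X=\bar\omega$, we find that the densities $e^{2Y}\omega_\Theta$ and $e^{2Y}\omega_t$ are the push-forwards of $e^{(2-\alpha)y}\varrho H_\theta$ and $e^{(2-\alpha)y}\varrho q$. Hence
\begin{equation}\label{derivs}
V:=e^{-2y}\Psi_\Theta\circ X=\Omega\,G_X(\varrho H_\theta),\qquad e^{-2y}\Psi_t\circ X=\Omega\,G_X(\varrho q).
\end{equation}
In particular $V\in\cB_\infty^{\gamma-\alpha}$. Put
\[
Q=e^{-2y}\Psi_Y\circ X,\qquad w=\frac{Q}{\Theta_\theta+2\chi h}-\Omega,\qquad E=e^{-2y}\Psi^e\circ X .
\]
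Since $e^{2\xi}\Theta_\theta=\Theta_\theta+2\chi h$, we have $Q\xi_t=(\Omega+w)(\chi h_t-H\zeta_{t\theta})$. The chain rule gives
\begin{equation}\label{source}
\begin{split}
\cF_t-\Omega Mh_t={}&\Omega\big[G_X(\varrho q)-\kappa G_0h_t\big]+\big(\chi w-(1-\chi)\Omega\big)h_t\\
&-(\Omega+w)H\zeta_{t\theta}+V\zeta_t-H_t\zeta_t-H\zeta_{tt}+E_t .
\end{split}
\end{equation}

\subsection{Step 4: The Angular Velocity along the Curves}

The deformation of the curves changes the angular velocity by an unbounded amount. Our choice of $\zeta$ removes this contribution.

\begin{lemma}\label{lem:w}
We have $w\in\cB^0_\infty$ and $Q-\Omega\in\cA_\infty^{\gamma-\alpha}$.
\end{lemma}

\begin{proof}
From $\Psi_{YY}=e^{2Y}\omega-\Psi_{\Theta\Theta}$ and \eqref{derivs} we obtain
\begin{align}
Q_\theta&=\bar\omega H_\theta+\Omega\,(\Theta_\theta G^1_X-\xi_\theta G^2_X)(\varrho H_\theta),\label{Qtheta}\\
Q_y&=-2Q+\bar\omega e^{2\xi}Y_y+\Omega\,(\zeta_yG^1_X-Y_yG_X^2)(\varrho H_\theta).\label{Qy}
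\end{align}
The circulation along a curve is the integral of $\omega$ inside it, and the enclosed areas are those of the initial circles. Writing $\langle\cdot\rangle_\theta$ for the mean in $\theta$, we get
\begin{equation}\label{Qmean}
\langle Q\Theta_\theta-V\xi_\theta\rangle_\theta=e^{-2y}\int_{-\infty}^ye^{2y'}\bar\omega(y')\dd y' .
\end{equation}
The right-hand side equals $\Omega$ for $y$ near $-\infty$.

Write $f\equiv f'$ when $f-f'\in\cA^0_\infty$. Since $2\gamma>\alpha$, the product of $\Omega$ with two elements of $\cA^\gamma_\infty$ is $\equiv0$. Apply Lemma~\ref{lem:green}(c) on the segment from the identity to $X$. With Lemma~\ref{lem:green}(a), it gives $\Omega(G^1_X-G^1_0)(\varrho H_\theta)\equiv0$. Moreover $\varrho H_\theta-\kappa h_\theta\in\cA^{2\gamma}_\infty$ and $\kappa G_0^1h=-(\partial_y+2-\alpha)a$. Therefore \eqref{Qtheta} yields
\[
Q_\theta\equiv\Omega\big[(2-\alpha)h_\theta-(\partial_y+2-\alpha)a_\theta\big]=\Omega\big[(2-\alpha)Mh_\theta-a_{y\theta}\big]\equiv-\Omega a_{y\theta}.
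\]
So $\PP Q\in\cA_\infty^{\gamma-\alpha}$, and \eqref{Qmean} gives $\langle Q\rangle_\theta\equiv\Omega$. Thus $Q\equiv\Omega(1-a_y)$, and
\[
w\equiv-\Omega(a_y+2h+\zeta_\theta)\equiv-\Omega\big[(\partial_y+2)a-(2+\nu)\Pi a\big]\equiv0
\]
by Lemma~\ref{lem:linear}(6). Each of these relations remains true after one $\theta$-derivative, so $w_\theta\equiv0$. Finally \eqref{Qy} gives $Q_y\in\cA^{-\alpha}_\infty$. Together with $h_y,\zeta_{\theta y}\in\cA^0_\infty$, this yields $w_y\in\cA_\infty^{-\alpha}$.
\end{proof}

\subsection{Step 5: The Nonlocal Term}

\begin{lemma}\label{lem:nonlocal}
The function $G_X(\varrho q)-\kappa G_0h_t$ has size $T^{1/2}$ in $\cB^\alpha_1$.
\end{lemma}

\begin{proof}
Let $f=\varrho h_t\in\cA^0_\infty$ and $X'=(y+\chi a,\theta+\zeta)$. The function to be estimated is
\[
-G_X\big(\varrho(H\zeta_t)_\theta\big)+G_0\big((\varrho-\kappa)h_t\big)+(G_{X'}-G_0)f+(G_X-G_{X'})f .
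\]
In the first two terms, the arguments have size $T^{1/2}$ in $\cA_1^{\gamma+\alpha/2}$. As $\gamma+\alpha/2>\alpha$, Lemma~\ref{lem:green}(a) and (c) give the required bound.

For the third term we use Lemma~\ref{lem:green}(d). The matrix $\mathrm{Id}-\mathsf A$ associated with $X'$ lies in $\cA^\gamma_\infty$. Since $\kappa G_0h_t=-a_t$, Lemma~\ref{lem:linear}(4) shows that $G_0^{n}f$ has size $T^{1/2}$ in $\cA_1^{\alpha/2}$. We conclude as for the first two terms.

For the last term, $X-X'=(\xi^\flat,0)$ with $\xi^\flat=\xi-\chi a$. We have $\xi^\flat-Mh\in\cB^{2\gamma}_\infty$, hence $\xi^\flat\in\cB^\alpha_\infty$. By Lemma~\ref{lem:green}(c), it suffices to bound
\[
\xi^\flat G^1_{X''}f-G^1_{X''}(\xi^\flat f)
\]
uniformly for $X''$ between $X'$ and $X$. The first part lies in $\cB^\alpha_\infty$, so it has size $T$ in $\cB^\alpha_1$. In the second part $\xi^\flat f\in\cA^\alpha_\infty$, which is the limiting case of Lemma~\ref{lem:green}(b). Its moments must be estimated. By \eqref{linear}, the moment of index $l\le0$ equals
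\[
-\kappa\iint\phi_l\,(F-\cR)F_\theta\,e^{\pm2i\theta}\dd y\dd\theta+O\big(e^{(2\gamma-\alpha)l}\big).
\]
After integration in time, the errors add up to $O(T)$. The main term is bounded, and we claim that its time integral is also $\lesssim e^{\alpha l/2}$. Indeed, \eqref{linear} gives
\[
(\partial_t+\Omega\partial_\theta)F=S-\Omega a_t .
\]
The right-hand side and its $\theta$-derivative lie in $\cA_1^{-\alpha/2}$. Hence $[F_\theta]_l+[FF_\theta]_l\lesssim e^{-\alpha l/2}$. Both functions have zero mean. The claim follows from Lemma~\ref{lem:transport}(c), applied with $f^*=1$ to $FF_\theta$ and with $f^*=\cR$ to $F_\theta$. It remains to observe that $\sum_{l\le0}\min(T,e^{\alpha l/2})\lesssim T^{1/2}$.
\end{proof}

\subsection{Step 6: End of the Proof of Existence}

We estimate the terms of \eqref{source}, multiplied by $\chi$, in $\cB^0_1$. The first has size $T^{1/2}$ by Lemma~\ref{lem:nonlocal}. The second has size $T$ by Lemmas~\ref{lem:linear}(1) and~\ref{lem:w}. The next three have size $T^{1/2}$ by Step~3, the rules \eqref{rules} and $\gamma+\alpha/2>\alpha$. For $H\zeta_{tt}$ we use Lemma~\ref{lem:linear}(5), together with the size $T$ of $H$ in $\cB^0_\infty$ and its bound in $\cB^\gamma_\infty$. Finally
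\[
E=\frac\beta4e^{2\xi}+\Re\sum_{n\ge2}\mathsf c_n(t)\,e^{(n-2)y+in\theta}e^{n(\xi+i\zeta)} .
\]
After multiplication by $\chi$ this series converges geometrically, by the choice of $\tau_0$. So $\chi E_t$ has size $T^{1/2}$ in $\cB^0_1$. Altogether,
\begin{equation}\label{small}
\|S^{\rm new}\|_{\cB^0_1}\lesssim T^{1/2}.
\end{equation}

Fix $\varepsilon$ as required in Step~3. When $\Lambda_1T$ is small, the right-hand side of \eqref{centre} is bounded independently of $\Lambda_1$. Let $\Lambda_1$ be four times this bound. For small $T$, the map $\mathcal T$ then sends the unit ball of the norm $\max(\|S\|_{\cB^0_1}/\varepsilon,\|\dot z\|_{L^\infty}/\Lambda_1)$ into the ball of radius $1/4$.

The map $\mathcal T$ is given by \eqref{centre} and \eqref{source}, with $Q$ determined by \eqref{Qtheta} and \eqref{Qmean}. These formulas involve only bounded multilinear operations and convergent power series. So $\mathcal T$ extends holomorphically to complex $(S,\dot z)$, with $G^\ii_X$ defined by its Neumann series. The identities used above persist by analytic continuation, and the estimates are unchanged. By Cauchy's inequality, $\mathcal T$ is a contraction of the ball of radius $1/2$. Its fixed point is real and yields a solution of \eqref{core}.

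It remains to check the stated properties. Let $\cX_t(e^{y+i\theta})=e^{Y+i\Theta}$. By \eqref{small} and Step~3, $\xi$, $\zeta$ and their gradients are $O(T^{1/2})$. This gives the bounds on $D\cX_t$ and $\partial_\rho\rr_\rho$. The second bound in \eqref{graphs} holds because $\rr_\rho\partial_t\rr_\rho=e^{2y}q/\Theta_\theta$ with $\rho=e^y$. The first bound in \eqref{stream} comes from Lemma~\ref{lem:w}. The other two follow from \eqref{derivs}, Lemma~\ref{lem:green} and $\Psi_{YY}=e^{2Y}\omega-\Psi_{\Theta\Theta}$, the contribution of $\Psi^e$ being of lower order. Theorem~\ref{th:exist} is proved. \qed

\section{Uniqueness and Stability}\label{sec:stability}

In this section we prove Theorem~\ref{th:stab}. All derivatives are now Cartesian. Let
\[
\dm(\rho)=\kappa\rho^{-1-\alpha}\dd\rho,\qquad\bar\Psi(r)=\frac{r^{2-\alpha}}{2-\alpha},
\]
so that $\int\mathbf 1_{B_\rho}\dm=(2-\alpha)r^{-\alpha}=\Delta\bar\Psi$.

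\subsection{A Strict Riesz Inequality}

\begin{proposition}\label{prop:riesz}
There is $\vartheta<1$, depending only on $\alpha$, with the following property. Let $(A_\rho)_{0<\rho\le r_*}$ be a measurable family of subsets of a bounded set, with $|A_\rho|=\pi\rho^2$. Put $\delta_\rho=\mathbf 1_{A_\rho}-\mathbf 1_{B_\rho}$ and $f=\int_0^{r_*}\delta_\rho\dm$. Then
\[
\|\nabla\Delta^{-1}f\|_{L^2}^2\le2\vartheta\int f\,\bar\Psi\dd x .
\]
\end{proposition}

\begin{proof}
Set $\delta_\rho=0$ for $\rho>r_*$. Let $\psi_\ell$ be the radial potential of $B_\ell$, defined by $\psi_\ell(0)=0$ and $\psi_\ell'(r)=\frac12\min(r,\ell^2/r)$. Then $\bar\Psi=\int\psi_\ell\dm(\ell)$. Define
\[
I(\rho,\ell)=-\int\delta_\rho\,\Delta^{-1}\delta_\ell,\qquad J(\rho,\ell)=\int\delta_\rho\,\psi_\ell=\int|\delta_\rho|\,|\psi_\ell-\psi_\ell(\rho)| .
\]
We have $\|\nabla\Delta^{-1}f\|^2_{L^2}=\iint I\dm\dm$ and $\cC_0:=\int f\bar\Psi=\iint J\dm\dm$. The Riesz rearrangement inequality \cite[Theorem 3.7]{LL} states that $\iint\mathbf 1_{A_\rho}(x)\mathbf 1_{A_\ell}(x')k(|x-x'|)$ is largest for concentric discs when $k\ge0$ is nonincreasing. With $k=\log_+(R'/\cdot)$ and $R'$ large, it reads
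\begin{equation}\label{riesz}
I(\rho,\ell)\le J(\rho,\ell)+J(\ell,\rho).
\end{equation}
This gives the result with $\vartheta=1$. To improve it, we show that for $\rho\le\ell/4$
\begin{equation}\label{far}
I(\rho,\ell)\le\tfrac12J(\rho,\ell)+C(\rho/\ell)^2J(\ell,\ell).
\end{equation}

By scaling we take $\ell=1$. Let $\varphi=\Delta^{-1}\delta_1$, $J_1=J(1,1)$ and $\Sigma=A_1\triangle B_1$. From the definition of $J_1$ and $|\Sigma|\le2\pi$,
\[
|\Sigma|\lesssim J_1^{1/2},\qquad\int_{\Sigma\cap\{|r-1|>1/4\}}\log(2+r)\dd x\lesssim J_1 .
\]
Recall that $\int_{\Sigma'}|x-x'|^{-1}\dd x'\lesssim|\Sigma'|^{1/2}$ for any set $\Sigma'$. Hence $|\nabla\varphi|\lesssim J_1^{1/2}$ on $B_{1/2}$. Since $\delta_1$ has zero mean, we may replace the kernel $\log|x-x'|$ by $\log(|x-x'|/(2+|x|))$. Its modulus is at most $C\log(2+|x'|)+\log_+(1/|x-x'|)$, so $\|\varphi\|_{L^\infty}\lesssim J_1^{1/4}+J_1$.

If $J_1$ exceeds a small absolute constant, then $I(\rho,1)\le2\pi\rho^2\|\varphi\|_{L^\infty}\lesssim\rho^2J_1$ and \eqref{far} holds. Otherwise we write $I(\rho,1)=-\int\delta_\rho(\varphi-\varphi(0))$. Outside $B_{1/2}$ we have $|\varphi-\varphi(0)|\le\frac14(\psi_1-\psi_1(\rho))$, so this region contributes at most $\frac14J(\rho,1)$. Inside, $\psi_1=r^2/4$. The area $\mathsf a=\int_{B_{1/2}}|\delta_\rho|$ therefore satisfies $\mathsf a\lesssim J(\rho,1)^{1/2}$ and $\mathsf a\le2\pi\rho^2$. Using $r\le\rho+|r^2-\rho^2|^{1/2}$, we get
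\[
\int_{B_{1/2}}|\delta_\rho|\,r\le\rho\,\mathsf a+2\big(\mathsf a\,J(\rho,1)\big)^{1/2}\lesssim\rho\,J(\rho,1)^{1/2}.
\]
The inner region thus contributes at most $C\rho J_1^{1/2}J(\rho,1)^{1/2}\le\frac14J(\rho,1)+C\rho^2J_1$. This proves \eqref{far}.

Let $L\ge4$. Among the pairs $\rho<\ell$, use \eqref{far} if $\ell>L\rho$ and \eqref{riesz} otherwise. Then
\[
\iint I\le2\cC_0-\iint_{\ell>L\rho}J(\rho,\ell)+C\iint_{\ell>L\rho}(\rho/\ell)^2J(\ell,\ell),
\]
all integrals being taken against $\dm\dm$. Since $\ell^{-\alpha}\psi_\ell'\le\bar\Psi'$, the last term is $\lesssim L^{\alpha-2}\cC_0$. On the other hand,
\[
\int_{L\rho}^\infty\psi'_\ell(r)\dm(\ell)\ge\tfrac12L^{-\alpha}\,r\max(r,\rho)^{-\alpha}.
\]
Integrating between $\rho$ and $r$ gives $\int_{L\rho}^\infty|\psi_\ell(r)-\psi_\ell(\rho)|\dm(\ell)\ge\frac14L^{-\alpha}|\bar\Psi(r)-\bar\Psi(\rho)|$. We obtain
\[
\iint I\le\big(2-\tfrac14L^{-\alpha}+CL^{\alpha-2}\big)\cC_0 .
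\]
Because $\alpha<1$, the factor is less than $2$ for large $L$.
\end{proof}

\subsection{The Relative Energy}

We work in the frame of the centre $z(t)$ of $\omega_1$. In this frame $\omega_1$ is transported by $u_1=\nabla^\perp\Psi^\sharp$, and we still denote by $u_2$ the velocity of $\omega_2$. Let $r_*$ be a small radius, fixed in Lemma~\ref{lem:coercive}, and split
\[
\bar\omega=\bar\omega^{\rm in}+\bar\omega^{\rm out},\qquad\bar\omega^{\rm in}=\int_0^{r_*}\mathbf 1_{B_\rho}\dm .
\]
The function $\bar\omega^{\rm out}$ is Lipschitz. Transporting both parts gives $\omega_n=\omega_n^{\rm in}+\omega_n^{\rm out}$ for $n=1,2$. Let $A_\rho(t)$ be the disc $B_\rho$ transported by $u_2$. For small $T$, both vorticities are supported in $B_{r_2}$, and $A_\rho,D_\rho\subset B_{2r_*}$ for $\rho\le r_*$. From now on, integrals against $\dm$ run over $(0,r_*)$. Set
\[
\delta_\rho=\mathbf 1_{A_\rho}-\mathbf 1_{D_\rho},\qquad f=\int\delta_\rho\dm=\omega_2^{\rm in}-\omega_1^{\rm in},\qquad\varphi=\Delta^{-1}f,\qquad v=\nabla^\perp\varphi ,
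\]
and $\cO=\|\omega_2^{\rm out}-\omega_1^{\rm out}\|_{L^2}^2$. The function $f$ has zero mean and lies in $L^p$ for some $p>2$. So $\varphi$ is bounded and Lipschitz, and $v\in L^2$. We write $u_2-u_1=v+\ee$. As $u_2^e-u_1^e$ is harmonic,
\begin{equation}\label{ebound}
\|\ee\|_{H^1(B_{r_3})}\lesssim\cO^{1/2}+\|u_2^e-u_1^e\|_{L^2(B_R)} .
\end{equation}

Let $P_\rho(t,\Theta)$ be the value of $\Psi^\sharp$ on $\partial D_\rho$, and let $P'_\rho$ be $P_\rho$ minus its mean in $\Theta$. Since the curve is material, \eqref{graphs} gives
\begin{equation}\label{Ptheta}
\partial_\Theta P_\rho=-\rr_\rho\,\partial_t\rr_\rho=O(\rho^2).
\end{equation}
Take a smooth cut-off $\chi_0$ supported in $[\frac12,2]$ and equal to $1$ on $[\frac23,\frac32]$. Define
\[
W_\rho=\Psi^\sharp-P_\rho+\big(1-\chi_0(r/\rho)\big)P'_\rho,\qquad\cC=\iint\delta_\rho W_\rho\dd x\dm,\qquad\cE=\cC-\tfrac12\|v\|_{L^2}^2+\cO .
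\]
The function $W_\rho$ is Lipschitz in $(t,x)$ and vanishes on $\partial D_\rho$. Put $\varepsilon_1=r_*^\gamma+T^{1/2}$ and $r'=|\cX_t^{-1}(x)|$. We integrate $\partial_r\Psi^\sharp$ along rays, using \eqref{graphs} and \eqref{stream}, and use \eqref{Ptheta} where $\chi_0\neq1$. This gives
\begin{equation}\label{W}
W_\rho(x)=\big(1+O(\varepsilon_1)\big)\big(\bar\Psi(r')-\bar\Psi(\rho)\big)\qquad\text{in }B_{2r_*}.
\end{equation}
In particular $\delta_\rho W_\rho=|\delta_\rho||W_\rho|$.

\begin{lemma}\label{lem:coercive}
If $r_*$ and then $T$ are small enough, we have $\cC+\|v\|_{L^2}^2+\cO\lesssim\cE$.
\end{lemma}

\begin{proof}
The map $\cX_t$ does not preserve area, so we transfer Proposition~\ref{prop:riesz} in a dual form. Let $\Phi=-\varphi\circ\cX_t$. Choose nested sets $A'_\rho$ of area $\pi\rho^2$, and numbers $c_\rho$, such that $A'_\rho$ lies between the strict and the non-strict sublevel set of $\bar\Psi-\Phi$ at the level $\bar\Psi(\rho)-c_\rho$. These sets are uniformly bounded, because $\Phi$ is bounded. Put
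\[
\mathcal N_\rho=\Big[\operatorname{sgn}(r-\rho)\big(\Phi-c_\rho-\bar\Psi+\bar\Psi(\rho)\big)\Big]_+ .
\]
Then $\int\mathcal N_\rho=\int(\mathbf 1_{A'_\rho}-\mathbf 1_{B_\rho})(\Phi-\bar\Psi)$. Let $\cC_0$ be the integral of Proposition~\ref{prop:riesz} for the family $(A'_\rho)$. That proposition gives
\[
\iint\mathcal N_\rho\dd x\dm\le\sqrt{2\vartheta\cC_0}\,\|\nabla\Phi\|_{L^2}-\cC_0\le\frac\vartheta2\|\nabla\Phi\|^2_{L^2}.
\]
Now $\delta_\rho$ equals $0$ or $\operatorname{sgn}(r'-\rho)$. By \eqref{W}, we have pointwise
\[
\delta_\rho\big(-\varphi-c_\rho-(1+C\varepsilon_1)W_\rho\big)\le\mathcal N_\rho\circ\cX_t^{-1}.
\]
Integrate in $x$ and $\rho$, using $\int\delta_\rho=0$, $\ \mathcal N_\rho\ge0$ and $|D\cX_t-\mathrm{Id}|\lesssim\varepsilon_1$. We find
\[
\|v\|_{L^2}^2-(1+C\varepsilon_1)\,\cC\le(1+C'\varepsilon_1)\frac\vartheta2\|v\|_{L^2}^2 .
\]
Since $\vartheta<1$, for small $\varepsilon_1$ this gives $\cC\ge(\frac12+c)\|v\|^2_{L^2}$ with some $c>0$.
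\end{proof}

\subsection{Conclusion of the Proof of Theorem~\ref{th:stab}}

Let $D_t=\partial_t+u_1\cdot\nabla$. We first show that
\begin{equation}\label{DtW}
|D_tW_\rho|\lesssim|W_\rho|\qquad\text{in }B_{2r_*}.
\end{equation}
Let $U=\partial_r\Psi^\sharp/r$, and let $x_\rho$ be the point of $\partial D_\rho$ on the ray through $x$. Where $\chi_0=1$, we use $u_1\cdot\nabla\Psi^\sharp=0$ and \eqref{Ptheta} to get
\[
D_tW_\rho(x)=\Psi^\sharp_t(x)-\Psi^\sharp_t(x_\rho)+\big(U(x)-U(x_\rho)\big)\,\rr_\rho\,\partial_t\rr_\rho .
\]
By \eqref{graphs} and \eqref{stream}, this is $O(\rho^{1-\alpha}|x-x_\rho|)=O(|W_\rho|)$. Elsewhere, $|\partial_tP_\rho|\lesssim\rho^{2-\alpha}$ and
\begin{equation}\label{gradP}
\big|\nabla\big(\chi_0(r/\rho)P'_\rho\big)\big|\lesssim\rho\,\mathbf 1_{r/2\le\rho\le2r}.
\end{equation}
Hence $|D_tW_\rho|\lesssim r^{2-\alpha}+\rho^{2-\alpha}\lesssim|W_\rho|$ there, which proves \eqref{DtW}.

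The field $v+\ee$ is divergence-free and $W_\rho=0$ on $\partial D_\rho$, so $\int_{D_\rho}(v+\ee)\cdot\nabla W_\rho=0$. The transport equations for the two indicator functions then give
\[
\dot\cC=\iint\delta_\rho D_tW_\rho\dd x\dm+\int f\,(v+\ee)\cdot\nabla\Psi^\sharp-\iint\delta_\rho\,(v+\ee)\cdot\nabla(\chi_0P'_\rho)\dd x\dm .
\]
Next, $f_t=-\dv(u_1f+(v+\ee)\omega_2^{\rm in})$ is bounded in $\dot H^{-1}$. Since $u_1\cdot\nabla\varphi=-v\cdot\nabla\Psi^\sharp$ and $v\cdot\nabla\varphi=0$,
\[
\frac{\mathrm d}{\mathrm dt}\,\frac12\|v\|_{L^2}^2=\int f\,v\cdot\nabla\Psi^\sharp-\int\omega_2^{\rm in}\,\ee\cdot\nabla\varphi .
\]
The singular term $\int f\,v\cdot\nabla\Psi^\sharp$ cancels in the difference. Four terms remain.

The term containing $D_tW_\rho$ is $O(\cC)$ by \eqref{DtW}. By \eqref{gradP}, the term containing $P_\rho'$ is bounded by $C\|v+\ee\|_{L^2(B_{r_3})}\|r\Xi\|_{L^2}$, where
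\[
\Xi(x)=\int|\delta_\rho(x)|\,\mathbf 1_{r/2\le\rho\le2r}\dm(\rho).
\]
Fix $x$, and let $\ell$ be the Lebesgue measure of the set of $\rho$ that contribute to $\Xi(x)$. Then $\Xi\lesssim r^{-1-\alpha}\ell$. For these $\rho$ we have $|W_\rho|\gtrsim r^{1-\alpha}|\rho-r'|$, so $\int|\delta_\rho||W_\rho|\dm\gtrsim r^{-2\alpha}\ell^2$. Hence $\|r\Xi\|_{L^2}^2\lesssim\cC$.

For the last two terms, recall that $\omega_2^{\rm in}$ and $\nabla^2\Psi^\sharp$ are bounded in $L^p(B_{3r_*})$ for some $p>2$. Writing $f=\Delta\varphi$, integrating by parts with a cut-off, and using the Sobolev embedding for $\ee$, we get
\[
\Big|\int f\,\ee\cdot\nabla\Psi^\sharp\Big|+\Big|\int\omega_2^{\rm in}\,\ee\cdot\nabla\varphi\Big|\lesssim\|v\|_{L^2}\|\ee\|_{H^1(B_{r_3})}.
\]

Finally, $\omega_2^{\rm out}-\omega_1^{\rm out}$ is transported by $u_2$ with source $-(v+\ee)\cdot\nabla\omega_1^{\rm out}$, and $\omega_1^{\rm out}$ is Lipschitz. Thus $\dot\cO\lesssim\cO^{1/2}\|v+\ee\|_{L^2(B_{r_3})}$. With \eqref{ebound} and Lemma~\ref{lem:coercive}, these bounds give the differential inequality for $\cE$. Moreover $\|K\star(\omega_2-\omega_1)\|_{L^2}\lesssim\|v\|_{L^2}+\cO^{1/2}$, since the outer difference has zero mean and bounded support. \qed

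\section{The Secondary Singularity}\label{sec:secondary}

\begin{proposition}\label{prop:second}
There is a bounded function $\lambda(t)$ such that the regular core satisfies
\[
\omega\big(t,z(t)+re^{i\Theta}\big)=(2-\alpha)r^{-\alpha}+r^{\mu_2-2}\Re\big(\lambda(t)e^{2i\Theta}\big)+O(1)\qquad\text{as }r\to0 .
\]
Moreover, $t^{-(2-\mu_2)/\alpha}\lambda(t)$ converges as $t\to0^+$ to $\mathsf c_2(0)$ times a nonzero constant depending only on $\alpha$.
\end{proposition}

\begin{proof}
Recall that $h=b\tilde h$ with $\tilde h\in\cA^\alpha_\infty$. The proof of Lemma~\ref{lem:b} shows that the modes $|k|\ne2$ of $b$ have order $0$ on $(-1,\alpha+\frac12)$. In the strip $-1<\Re s<\nu+\alpha$, the function $b_2$ has a single pole, at $s=\nu$, with a residue $b_*\ne0$. By Stirling's formula, $b_2(s)-b_*/(s-\nu)$ has order $0$ there. For $\Re s<\nu$, the multiplier $(s-\nu)^{-1}$ acts as $-e^{\nu y}\int_y^\infty e^{-\nu y'}(\cdot)\dd y'$. Consequently, as $y\to-\infty$,
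\[
h=\Re\big(\mathfrak a(t)e^{\nu y+2i\theta}\big)+O(e^{\alpha y}),\qquad\mathfrak a(t)=-2b_*\int_\R e^{-\nu y}\,\tilde h_2(t,y)\dd y .
\]
We have $\xi=h+O(e^{2\gamma y})$ and $\omega=(2-\alpha)r^{-\alpha}e^{\alpha\xi}$ near the centre. Replacing $(y,\theta)$ by $(Y,\Theta)$ in the expansion of $h$ costs $O(r^{2\gamma})$. Since $2\gamma>\alpha$, the expansion of $\omega$ follows with $\lambda=\kappa\mathfrak a$.

By Theorem~\ref{th:stab}, the regular cores built for different values of $T$ coincide. We may therefore compute $\lambda(t)$ with $T=t$. Duhamel's formula gives
\[
\tilde h_2(t)=\frac{e^{-2it\Omega}-1}{\Omega}\,\tilde\cR_{0,2}+\int_0^t\frac{e^{-2i(t-t')\Omega}-1}{\Omega}\,\tilde S_2(t')\dd t' .
\]
By \eqref{small}, the last term is $O(t^{1/2}\min(t,\Omega^{-1}))$. The function $\tilde\cR_{0,2}$ is bounded and tends to $\mathsf c_2(0)/(2b_2(0))$ as $y\to-\infty$. Substituting $x=t\Omega$ and using dominated convergence, we get
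\[
t^{\nu/\alpha-1}\int_\R e^{-\nu y}\tilde h_2\dd y\longrightarrow\frac{\mathsf c_2(0)}{2\alpha b_2(0)}\int_0^\infty x^{\nu/\alpha-2}\big(e^{-2ix}-1\big)\dd x .
\]
The last integral converges because $0<\nu<\alpha$, and its real part is negative. Finally $1-\nu/\alpha=(2-\mu_2)/\alpha$.
\end{proof}

\section{The Case of Several Vortices}\label{sec:several}

We now prove Theorem~\ref{main}. Let $\omega$ be any weak solution with datum \eqref{data}. It is carried by a measure-preserving flow. Since $\omega_0\in L^1\cap L^p$ for some $p>2$, its velocity $u$ is bounded by a constant depending only on $\omega_0$. Transporting each term of \eqref{data} separately, we write $\omega=\sum_i\omega^i+g$, where $g$ is bounded in $L^1\cap L^\infty$.

Choose $R_i'<R_i$ larger than the radius of $\bar\omega_i$. Up to a time depending only on $\omega_0$, the support of $\omega^i$ stays in a fixed compact subset of $B(z_i,R'_i)$, and $\omega-\omega^i=\beta_i$ on this disc. The field $u^{e,i}=K\star(\omega-\omega^i)$ is bounded, and
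\[
\partial_tu^{e,i}=-\nabla^\perp\Delta^{-1}\dv\big(u\,(\omega-\omega^i)\big)
\]
is bounded in $L^2$. So $u^{e,i}$ is an external field on $B(z_i,R_i')$, with $\Lambda$ depending only on $\omega_0$.

After normalizing the intensity, Theorem~\ref{th:exist} provides a regular core in this field, on an interval $[0,T]$ depending only on $\omega_0$. By Theorem~\ref{th:stab} with equal external fields and Gr\"onwall's lemma, this core is $\omega^i$. Thus every weak solution has regular cores. Points $(ii)$ and $(iii)$ follow from Proposition~\ref{prop:second}, since $\mathsf c_2(0)\ne0$ exactly when the strain of $u^{e,i}(0)$ at $z_i$ is nonzero.

It remains to prove uniqueness. Let $\hat\omega=\sum_i\hat\omega^i+\hat g$ be a second weak solution, with velocity $\hat u$. Let $\cE_i$ be given by Theorem~\ref{th:stab} for the pair $(\omega^i,\hat\omega^i)$. Let $\varphi=\Delta^{-1}(\hat g-g)$. Its gradient is bounded, and it belongs to $L^2$ because $\hat g-g=\dv\int_0^t(ug-\hat u\hat g)$. Put
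\[
\mathcal Z=\sum_i\cE_i+\tfrac12\|\nabla\varphi\|_{L^2}^2 .
\]
Then $\|\hat u-u\|_{L^2}^2$ and $\|\hat u^{e,i}-u^{e,i}\|^2_{L^2}$ are $\lesssim\mathcal Z$. Hence $\dot\cE_i\lesssim\mathcal Z$. For the background,
\[
\frac{\mathrm d}{\mathrm dt}\,\frac12\|\nabla\varphi\|^2_{L^2}=-\int(\hat g-g)\,u\cdot\nabla\varphi-\int\hat g\,(\hat u-u)\cdot\nabla\varphi .
\]
The last term is $O(\mathcal Z)$. In the other one, $\hat g-g$ vanishes on the discs $B(z_i,R'_i)$. We may therefore replace $u$ by $(1-\chi_1)u$, where $\chi_1$ is a smooth cut-off supported in these discs and equal to $1$ near the supports of the cores. The Calder\'on--Zygmund inequality gives $\|\nabla((1-\chi_1)u)\|_{L^p}\lesssim p$ for all $p\ge2$. Writing $\hat g-g=\Delta\varphi$ and integrating by parts as in \cite{Y63}, we obtain
\[
\dot{\mathcal Z}\lesssim\mathcal Z+p\,\mathcal Z^{1-1/p}\qquad\text{for all }p\ge2,\qquad\mathcal Z(0)=0 .
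\]
The choice $p=\log(1/\mathcal Z)$ and Osgood's lemma give $\mathcal Z=0$ on $[0,T]$. Thus $\hat\omega=\omega$, and Theorem~\ref{main} is proved. \qed

\begin{thebibliography}{99}\small
\bibitem{Arnold} V.~I. Arnold, Conditions for nonlinear stability of stationary plane curvilinear flows of an ideal fluid, \emph{Dokl. Akad. Nauk SSSR} 162 (1965).
\bibitem{BC} T.~Binz and M.~P. Coiculescu, The stability and uniqueness of the power-law vortex, arXiv:2612.10078.
\bibitem{Brenier} Y.~Brenier, Remarks on the derivation of the hydrostatic Euler equations, \emph{Bull. Sci. Math.} 127 (2003).
\bibitem{Chemin} J.-Y. Chemin, Le syst\`eme de Navier--Stokes incompressible soixante dix ans apr\`es Jean Leray, \emph{S\'emin. Congr.} 9 (2004).
\bibitem{Choi} H.~Choi, Nonuniqueness of solutions to 2D incompressible Euler equations with unbounded vorticity, arXiv:2610.37653.
\bibitem{Coic} M.~P. Coiculescu, Non-uniqueness of weak solutions to the unforced two-dimensional Euler equations with vorticity in $L^1\cap L^p$, Parts I and II, arXiv:2610.30655 and arXiv:2611.10211.
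\bibitem{DL} R.~J. DiPerna and P.-L. Lions, Ordinary differential equations, transport theory and Sobolev spaces, \emph{Invent. Math.} 98 (1989).
\bibitem{DM} R.~J. DiPerna and A.~J. Majda, Concentrations in regularizations for 2-D incompressible flow, \emph{Comm. Pure Appl. Math.} 40 (1987).
\bibitem{DEL} T.~D. Drivas, T.~M. Elgindi and J.~La, Propagation of singularities by Osgood vector fields and for 2D inviscid incompressible fluids, arXiv:2203.15554.
\bibitem{EMS} T.~M. Elgindi, R.~W. Murray and A.~R. Said, Wellposedness and singularity formation beyond the Yudovich class, arXiv:2312.17610.
\bibitem{Elling} V.~Elling, Algebraic spiral solutions of 2d incompressible Euler, \emph{J. Differential Equations} 255 (2013).
\bibitem{Galeati} L.~Galeati, The 2D Euler equations are well-posed for generic initial data in $L^2$, arXiv:2604.14100.
\bibitem{Hor} L.~H\"ormander, \emph{The Analysis of Linear Partial Differential Operators III}, Springer, 1985.
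\bibitem{HQSZ1} T.~Y. Hou, X.~Qin, P.~Song and W.~Zhang, Nonuniqueness of the 2D Euler evolutions with $L^1\cap L^p$ vorticity, arXiv:2610.40553.
\bibitem{HQSZ2} T.~Y. Hou, X.~Qin, P.~Song and W.~Zhang, A sharp uniqueness-nonuniqueness dichotomy for neutral vortex arrays in 2D Euler equations, arXiv:2610.40552.
\bibitem{Kato} T.~Kato, Wave operators and similarity for some non-selfadjoint operators, \emph{Math. Ann.} 162 (1966).
\bibitem{LM} C.~Lacave and E.~Miot, Uniqueness for the vortex-wave system when the vorticity is constant near the point vortex, \emph{SIAM J. Math. Anal.} 41 (2009).
\bibitem{LL} E.~H. Lieb and M.~Loss, \emph{Analysis}, 2nd ed., American Mathematical Society, 2001.
\bibitem{MP} C.~Marchioro and M.~Pulvirenti, On the vortex-wave system, in \emph{Mechanics, Analysis and Geometry: 200 Years after Lagrange}, North-Holland, 1991.
\bibitem{Mengual} F.~Mengual, Non-uniqueness of admissible solutions for the 2D Euler equation with $L^p$ vortex data, arXiv:2304.09578.
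\bibitem{SWZ} F.~Shao, D.~Wei and Z.~Zhang, Self-similar algebraic spiral solution of 2-D incompressible Euler equations, \emph{Ann. PDE} (2025).
\bibitem{Vishik} M.~Vishik, Instability and non-uniqueness in the Cauchy problem for the Euler equations of an ideal incompressible fluid, Parts I and II, preprints, 2018.
\bibitem{WP} Y.~H. Wan and M.~Pulvirenti, Nonlinear stability of circular vortex patches, \emph{Comm. Math. Phys.} 99 (1985).
\bibitem{Y63} V.~I. Yudovich, Non-stationary flows of an ideal incompressible fluid, \emph{Zh. Vychisl. Mat. Mat. Fiz.} 3 (1963).
\bibitem{Y95} V.~I. Yudovich, Uniqueness theorem for the basic nonstationary problem in the dynamics of an ideal incompressible fluid, \emph{Math. Res. Lett.} 2 (1995).
\end{thebibliography}

\end{document}
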